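\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.6em,label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\Hol}{\mathcal H}
\newcommand{\Conf}{\mathcal N}
\newcommand{\bz}{\mathbf z}
\newcommand{\bx}{\mathbf x}
\newcommand{\bw}{\mathbf w}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\title[Realizations of weighted Bergman processes]
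{Canonical analytic realizations of all weighted Bergman processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Fang, Guo, Hou and Zhou realized the invariant hyperbolic determinantal
processes as zero sets of canonical random analytic functions. We prove that
the determinantal process of every weighted Bergman space on the disk has such
a realization, with no symmetry, smoothness or growth assumption on the weight.
The normalized squared modulus of the function is the density of the Palm
measure, and its joint moments are Bergman determinants divided by Cauchy
determinants. When polynomials are dense, the function is the limit in law of
the Blaschke products of the finite ensembles, multiplied by reversed
orthonormal polynomials. In the invariant case we replace the moment assumption
in the classification of covariant realizations by a necessary and sufficient
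tail condition. On a multiply connected domain with analytic boundary the
realization persists, with a Szeg\H{o} kernel twisted by a character that is
necessarily random.
\end{abstract}
\maketitle

\section{Introduction}

Which determinantal point processes are the zeros of a natural random analytic
function? The first example on the disk is due to Peres and Vir\'ag~\cite{PV}:
the power series with independent standard complex Gaussian coefficients
vanishes on the determinantal process of the unweighted Bergman space. Let
$H_\alpha$ be the process attached to the weight $(1-|z|^2)^{\alpha-1}$.
Krishnapur~\cite{Kr} obtained $H_\alpha$ for integer $\alpha$ from determinants
of Gaussian matrix series, and raised the question for other $\alpha$. Fang,
Guo, Hou and Zhou~\cite{FGHZ} recently answered it. Their function $F_\alpha$
is a limit of finite Blaschke products and is determined by its zeros up to a
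uniform phase. Their proof uses the rotation invariance of the weight, the beta
laws of the radii, and the growth rate of the intensity.

We show that none of these features is needed. Every weighted Bergman process
on the disk, with kernel $K$, is the zero set of a canonical random analytic
function with covariance $(1-z\bar w)K(z,w)$. We compute all joint moments of
this function and prove the convergence of the finite products for general
weights. We then find the exact reach of the classification in~\cite{FGHZ},
and describe what happens when the disk is replaced by another domain.

\subsection{The setting and four main results}

Let $\Omega\subset\C$ be a bounded domain. We write $\Hol(\Omega)$ for the
analytic functions on $\Omega$ with locally uniform convergence,
$\Conf(\Omega)$ for the locally finite configurations with vague convergence,
and $Z(f)$ for the zero divisor of $f$. Simple configurations are treated as
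sets. Area measure is $dm$, and $D_r=\{|z|<r\}$, $\D=D_1$, $\T=\partial\D$.

Let $\mu$ be a positive Radon measure on $\Omega$. A \emph{Bergman module} is a
nonzero space $\cA\subset\Hol(\Omega)$ which is a Hilbert space in the norm of
$L^2(\mu)$ and satisfies:
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $\sup_E|f|\le C_E\norm f$ for each compact $E\subset\Omega$;
\item $\varphi f\in\cA$ if $f\in\cA$ and $\varphi$ is bounded and analytic on
$\Omega$;
\item $f/(z-a)\in\cA$ if $f\in\cA$, $a\in\Omega$ and $f(a)=0$.
\end{enumerate}
Conditions (B2) and (B3) are automatic for the Bergman space
$A^2(\mu)=\Hol(\Omega)\cap L^2(\mu)$, and (B1) only says that it has a locally
bounded reproducing kernel. For example, every nonzero Bergman space with a
positive continuous weight is a Bergman module. The measure may also be
infinite, singular or atomic.

Let $K$ be the reproducing kernel of $\cA$, and let $\PP$ be the determinantal
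law with kernel $K$ relative to $\mu$. For a tuple $\bz=(z_1,\dots,z_k)$ of
distinct points, let $\cA(\bz)$ be the subspace vanishing on $\bz$. Its
determinantal law $\PP^{\bz}$ is the reduced Palm measure of $\PP$. For any
kernel we abbreviate $K[\bz]=\det[K(z_i,z_j)]$. The Szeg\H{o} kernel of the
disk is $S(z,w)=(1-z\bar w)^{-1}$.

For an open set $B\Subset\Omega$ and a simple configuration $\xi$, let
$L_{B,\xi}$ be the reproducing kernel of the space
\begin{equation}\label{eq:LB}
 \{f\in\cA: f=0\text{ on }\xi\cap B\},\qquad
 \norm f_B^2=\int_{\Omega\setminus B}|f|^2\,d\mu .
\end{equation}
Lemma~\ref{lem:norm} shows that this is a Hilbert space.

\begin{theorem}[Canonical realization for every weight]\label{thm:main}
Let $\cA$ be a Bergman module on $\D$. There is a Borel map $\xi\mapsto A_\xi$
from $\Conf(\D)$ to $\Hol(\D)$ such that, for $\Xi\sim\PP$ and an independent
uniform $U\in\T$, the function $F=UA_\Xi$ has the following properties.
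\begin{enumerate}
\item Almost surely $Z(F)=\Xi$. For each sequence $r_n\uparrow1$, almost surely
\begin{equation}\label{eq:reconstruction}
 \frac{F(z)\overline{F(w)}}{1-z\bar w}=\lim_{n\to\infty}L_{D_{r_n},\Xi}(z,w)
 \quad\text{locally uniformly}.
\end{equation}
The rate is bounded independently of the weight: if $\mu(\{a\})=0$ and
$|a|<r<1$, then
\begin{equation}\label{eq:rate}
 \E\left|\frac{|F(a)|^2}{(1-|a|^2)L_{D_r,\Xi}(a,a)}-1\right|^2
 \le\frac{(1-r^2)(1-|a|^2)}{(r-|a|)^2}.
\end{equation}
\item For all distinct $z_1,\dots,z_k$, almost surely
\begin{equation}\label{eq:palm}
 \frac{d\PP^{\bz}}{d\PP}(\Xi)=\frac{S[\bz]}{K[\bz]}\prod_{j=1}^k|F(z_j)|^2 .
\end{equation}
The case $k=1$ determines $A_\Xi$ up to a phase, and so determines the law
of~$F$.
\item One has $\E\sup_{D_r}|F|^p<\infty$ for all $r<1$ and $p>0$, and
\begin{equation}\label{eq:moments}
 \E\prod_{j=1}^kF(z_j)\overline{F(w_j)}
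 =\frac{\det[K(z_i,w_j)]_{i,j=1}^k}{\det[(1-z_i\bar w_j)^{-1}]_{i,j=1}^k},
\end{equation}
where the singularities on the right are removable.
\end{enumerate}
\end{theorem}

Moments with unequal numbers of factors $F$ and $\overline F$ vanish because of
the phase, so~\eqref{eq:moments} gives all joint moments. For the Gaussian
series of~\cite{PV} it reduces to Borchardt's identity. We call $F$ the
\emph{canonical function} of $\cA$.

Next let $\mu$ be a finite measure on $\D$ with infinite support. Let
$p_0,p_1,\dots$ be its orthonormal polynomials, with positive leading
coefficients, and put $p_N^*(z)=z^N\overline{p_N(1/\bar z)}$. Let $\Xi_N$ be
the $N$-point ensemble with density proportional to $|\Delta(\bx)|^2$ relative
to $\mu^{\otimes N}$, where $\Delta$ is the Vandermonde determinant. Define
\begin{equation}\label{eq:FN}
 F_N(z)=p_N^*(z)\prod_{x\in\Xi_N}\frac{z-x}{1-z\bar x}.
\end{equation}
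The only assumption we need is
\begin{equation}\label{eq:bpe}
 \sum_{n\ge0}|p_n(z)|^2\quad\text{is locally bounded in }\D .
\end{equation}
It holds for every integrable positive continuous weight, and for every
rotation-invariant $\mu$ whose support is not compact in $\D$.

\begin{theorem}[Finite products and continuity]\label{thm:finite}\
\begin{enumerate}
\item Under~\eqref{eq:bpe}, the closure of the polynomials in $L^2(\mu)$ is a
Bergman module. If $F$ is its canonical function, then
\[
 (F_N,\Xi_N)\Longrightarrow(F,Z(F))\quad\text{in }\Hol(\D)\times\Conf(\D),
\]
and all joint moments converge. Conversely, \eqref{eq:bpe} holds whenever
$\sup_N\E|F_N(z)|^2$ is locally bounded.
\item Suppose also that $\mu$ is rotation invariant and $\mu(\{0\})=0$, and put
$M(s)=\int|z|^{2s}d\mu$. Then $|F(0)|^{2u}$ is integrable exactly when
$M(\operatorname{Re}u)<\infty$, and in that case
\begin{equation}\label{eq:mellin}
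 \E|F(0)|^{2u}=\lim_{N\to\infty}M(N)^{-u}\prod_{n=0}^{N-1}\frac{M(n+u)}{M(n)}.
\end{equation}
\item Let $\cA_j$ and $\cA$ be Bergman modules on $\D$ such that
$\mu_j\to\mu$ vaguely and $K_j\to K$ locally uniformly. Then the canonical
functions converge in law, jointly with their zeros.
\end{enumerate}
\end{theorem}

For $d\mu_\alpha=\frac\alpha\pi(1-|z|^2)^{\alpha-1}dm$ one has
$K(z,w)=(1-z\bar w)^{-\alpha-1}$ and $\PP=H_\alpha$. The polynomial $p_N^*$ is
the constant
$\binom{N+\alpha}{N}^{1/2}\sim N^{\alpha/2}\Gamma(1+\alpha)^{-1/2}$. Hence the
function of~\cite{FGHZ} is $F_\alpha=\Gamma(1+\alpha)^{1/2}F$, and we recover
Theorems~1.1 and~1.3(i) of that paper, where the limit~\eqref{eq:mellin} is
expressed through the Barnes function. For every real $\alpha>0$ we obtain in
addition
\[
 \E\prod_{j=1}^kF_\alpha(z_j)\overline{F_\alpha(w_j)}
 =\Gamma(1+\alpha)^k\,
 \frac{\det[(1-z_i\bar w_j)^{-\alpha-1}]}{\det[(1-z_i\bar w_j)^{-1}]} .
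\]

For $\phi\in\Aut(\D)$ and $a=\phi^{-1}(0)$, put
$C_{\alpha,\phi}(z)=(1-|a|^2)^{-\alpha/2}(1-\bar az)^\alpha$, using the
principal branch. A \emph{covariant realization} of $H_\alpha$ is a random
$G\in\Hol(\D)$ such that $Z(G)\sim H_\alpha$ and
$G\circ\phi\overset d=C_{\alpha,\phi}G$ for all $\phi$.
By~\cite[Theorem~1.2]{FGHZ}, $F_\alpha$ is a covariant realization, and every
covariant realization with $\E(\log|G(0)|)^2<\infty$ satisfies
\begin{equation}\label{eq:scale}
 G\overset d=\Lambda F_\alpha,\qquad
 \Lambda>0\text{ a random constant independent of }F_\alpha .
\end{equation}
Call a random variable $Y\ge0$ \emph{thin} if $t\,\Prob\{Y>t\}\to0$ as
$t\to\infty$. Integrable variables are thin, and so are finite sums of thin
variables.

\begin{theorem}[Sharp classification]\label{thm:class}
Let $\alpha>0$.
\begin{enumerate}
\item A covariant realization $G$ of $H_\alpha$ satisfies~\eqref{eq:scale} if
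and only if $|G'(0)/G(0)|$ is thin.
\item It satisfies~\eqref{eq:scale} whenever at least one of $\log^+|G(0)|$ and
$\log^-|G(0)|$ is thin.
\item For every $c>0$ there is a covariant realization that
violates~\eqref{eq:scale}, although $\limsup_{t\to\infty}t\,\Prob\{Y>t\}\le c$
for each of the three variables $Y$ in \textup{(i)} and \textup{(ii)}.
\end{enumerate}
\end{theorem}

The last theorem concerns other domains. Suppose that $\Omega$ is bounded by
$q+1$ disjoint analytic Jordan curves. Fix points $c_1,\dots,c_q$, one in the
interior of each hole, and let $\omega$ be harmonic measure at a fixed point of
$\Omega$. For $\theta\in[0,1)^q$, let $H^2_\theta$ be the Hardy space
$H^2(\Omega)$ with squared norm
\[
 \int_{\partial\Omega}|f|^2w_\theta\,d\omega,\qquad
 w_\theta(z)=\prod_{j=1}^q|z-c_j|^{2\theta_j},
\]
and let $S_\theta$ be its reproducing kernel.

\begin{theorem}[General domains]\label{thm:domains}
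Let $\cA$ be a Bergman module on a bounded domain $\Omega$, and let
$\Xi\sim\PP$.
\begin{enumerate}
\item For every increasing exhaustion of $\Omega$ by open sets
$B_n\Subset\Omega$, the kernels $L_{B_n,\Xi}$ converge locally uniformly almost
surely. The limit $L_\Xi$ does not depend on the exhaustion. Almost surely
$\{z:L_\Xi(z,z)=0\}=\Xi$, and for every tuple $\bz$ of distinct points
\begin{equation}\label{eq:palm-general}
 \frac{d\PP^{\bz}}{d\PP}(\Xi)=\frac{L_\Xi[\bz]}{K[\bz]} .
\end{equation}
\item If $\Omega$ is bounded by $q+1$ disjoint analytic Jordan curves, then
almost surely
\begin{equation}\label{eq:twisted}
 L_\Xi(z,w)=F(z)\overline{F(w)}\,S_\theta(z,w),\qquad Z(F)=\Xi,
\end{equation}
for a unique $\theta\in[0,1)^q$ and a function $F\in\Hol(\Omega)$ that is unique
up to a phase. Both can be taken to be Borel functions of $\Xi$.
\item If $q\ge1$ in \textup{(ii)}, then $\theta$ is not almost surely constant.
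Moreover, there are no random $G\in\Hol(\Omega)$ and deterministic function $s$
such that $(d\PP^z/d\PP)(\Xi)=s(z)|G(z)|^2$ almost surely for every $z$.
\end{enumerate}
\end{theorem}

Thus, among these domains, a formula of the type~\eqref{eq:palm} holds exactly
for the simply connected ones. We do not obtain a factorization of $L_\Xi$ on
infinitely connected domains, and we treat the finite ensembles only on the
disk.

\subsection{Method of proof and earlier work}

The function in~\cite{FGHZ} is identified through its logarithm, by means of
centered linear statistics. We work instead with the kernels $L_{B,\Xi}$. Their
determinants are local densities of Palm measures, and therefore martingales in
$B$. Multiplication by a Blaschke factor is a contraction for $\norm\cdot_B$.
This bounds products of diagonal values by determinants, and so bounds the
martingales in every $L^p$. As $B$ exhausts the disk, the same multiplication
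becomes an isometry. This forces the limit kernel to be the Szeg\H{o} kernel
times a kernel of rank one, which is $F(z)\overline{F(w)}$.

For the finite products we prove an exact moment identity. It shows that the
fourth moment of $|F_N(z)|$ is asymptotically the smallest one compatible with
convergence of the Palm measures. Points near the circle therefore leave no
additional randomness in the modulus. An estimate on the angle between two
subspaces replaces the rotation argument of~\cite{FGHZ} for the phase.

Several ideas come from work of Bufetov and his collaborators. The restriction
of $L_{B,\xi}$ to $\Omega\setminus B$ is the conditional kernel of Bufetov, Qiu
and Shamov~\cite{BQS}, who discovered its martingale property. Bufetov, Fan and
Qiu~\cite{BFQ} used bounded analytic multipliers to prove that Bergman processes
are equivalent to their Palm measures, for general weights and domains. On the
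disk, Bufetov and Qiu~\cite{BQ} expressed the densities as regularized Blaschke
products when $\int(1-|z|)^2K(z,z)\,d\mu<\infty$. For the unweighted process,
Bufetov~\cite{Buf} deduced that the conditional measures are $L$-ensembles
built on the Szeg\H{o} kernel. What is added here is the analytic factorization
for all weights, the moment formula, and the limit theorem.

Gaussian functions cannot serve in this generality. Abreu~\cite{Abreu} proved
that the series of~\cite{PV} is essentially the only nondegenerate Gaussian
analytic function with Hermitian determinantal zeros. Li, Liu and
Najnudel~\cite{LLN} obtained that series as the limit of Blaschke products of
truncated circular beta ensembles, which extend the unweighted ensemble in a
different direction.

Theorem~\ref{thm:class} follows the reduction in~\cite{FGHZ} to an invariant
harmonic field. The new step is a Liouville theorem with optimal tails.
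Nonconstant invariant random analytic functions on the disk were constructed by
Buhovsky and by Ivrii and Kreitner, see~\cite{IK}, and they already show that
some hypothesis is needed. Theorem~\ref{thm:domains}(ii) uses the model theorem
of Abrahamse and Douglas~\cite{AD}.

\subsection{Organization}

Section~\ref{sec:prelim} recalls the facts we need about kernels and
determinantal processes. Theorems~\ref{thm:domains}(i) and~\ref{thm:main} are
proved in Section~\ref{sec:realization}, Theorem~\ref{thm:finite} in
Section~\ref{sec:finite}, and Theorem~\ref{thm:class} in
Section~\ref{sec:class}. Section~\ref{sec:domains} completes the proof of
Theorem~\ref{thm:domains}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Reproducing kernels}

A function that is analytic in $\bz$ and antianalytic in $\bw$ is determined by
its values on $\bz=\bw$. We refer to this as \emph{polarization}. By
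antisymmetry, $\det[K(z_i,w_j)]$ is divisible by
$\Delta(\bz)\overline{\Delta(\bw)}$. In particular $K[\bz]/|\Delta(\bz)|^2$
extends continuously to $\Omega^k$. Cauchy's formula reads
\begin{equation}\label{eq:cauchy}
 \det[S(z_i,w_j)]=\frac{\Delta(\bz)\overline{\Delta(\bw)}}
 {\prod_{i,j}(1-z_i\bar w_j)}.
\end{equation}

Let $W$ be a Hilbert space of functions with reproducing kernel $\kappa$. The
Gram--Schmidt process applied to the vectors $\kappa(\cdot,z_j)$ gives
\begin{equation}\label{eq:gram}
 \kappa[\bz]=\prod_{j=1}^k
 \sup\{|f(z_j)|^2:\norm f\le1,\ f(z_i)=0\text{ for }i<j\}.
\end{equation}
If $\kappa[\bx]>0$, the kernel $\kappa^{\bx}$ of the subspace vanishing on $\bx$
is a Schur complement, and
\begin{equation}\label{eq:schur}
 \kappa^{\bx}[\bz]=\kappa[\bx,\bz]/\kappa[\bx].
\end{equation}
Write $\Gr$ for a Gram determinant. If $\kappa[\bz]>0$ and $P$ is the orthogonal
projection onto the span of the $\kappa(\cdot,z_i)$, then for
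$v_1,\dots,v_k\in W$
\begin{equation}\label{eq:projection}
 \Gr(Pv_1,\dots,Pv_k)=|\det[v_j(z_i)]|^2/\kappa[\bz].
\end{equation}

Define the operator $T_B$ on $\cA$ by $\ip{T_Bf}f=\int_B|f|^2d\mu$.

\begin{lemma}\label{lem:norm}
For $B\Subset\Omega$, the operator $T_B$ is trace class and $\norm{T_B}<1$.
Hence $\norm\cdot_B$ is an equivalent norm on $\cA$, with reproducing kernel
$K_B(\cdot,w)=(I-T_B)^{-1}K(\cdot,w)$. For distinct points, $K[\bx]>0$ and
$K_B[\bx]>0$.
\end{lemma}
\begin{proof}
We have $0\le T_B\le I$, and the trace is $\int_BK(z,z)\,d\mu<\infty$. If the
norm were $1$, then $\ker(I-T_B)$ would be nonzero and finite dimensional. This
space consists of the functions that vanish $\mu$-almost everywhere off $B$, so
it is stable under multiplication by $z$. That is impossible, because
$f,zf,z^2f,\dots$ are linearly independent for $f\ne0$. The formula for $K_B$
follows from $\norm f_B^2=\ip{(I-T_B)f}f$.

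By (B3), some $f\in\cA$ is nonzero at all points of $\bx$. Its polynomial
multiples take arbitrary values on $\bx$, so the evaluations at these points
are linearly independent.
\end{proof}

In particular $L_{B,\xi}=K_B^{\xi\cap B}$ is a Borel function of $\xi$.

\subsection{Determinantal processes}

We use four standard facts. They apply to $\cA$ and to its closed subspaces.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item On the event that it has $n$ points, $\Xi\cap B$ has the symmetric density
$\det(I-T_B)K_B[\bx]/n!$ relative to $\mu^{\otimes n}$ on $B^n$~\cite{ST}. This
is the usual formula for the Janossy densities: if $e_j$ is an orthonormal
eigenbasis of $T_B$ with eigenvalues $\lambda_j$, then
$K_B(z,w)=\sum_j e_j(z)\overline{e_j(w)}/(1-\lambda_j)$.
\item The theorem of Shirai and Takahashi~\cite{ST}: for Borel $u\ge0$,
\[
 \E\sum_{a\in\Xi}u(a,\Xi)
 =\iint u(a,\xi\cup\{a\})\,d\PP^a(\xi)\,K(a,a)\,d\mu(a).
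\]
\item The tail $\sigma$-field of $\PP$ is trivial~\cite{BQS,OO}.
\item If the kernels converge locally uniformly and the reference measures
converge vaguely, then the processes converge in law. Indeed, the Fredholm
series of each Laplace functional converges termwise, and Hadamard's inequality
dominates it.
\end{enumerate}

\subsection{A second-moment criterion}

\begin{lemma}\label{lem:criterion}
Let $\Xi_n\Longrightarrow\Xi\sim\PP$. Let $R\in L^2(\PP)$ be real, and let $R_n$
be real square-integrable variables defined jointly with $\Xi_n$. Assume that
$\E[R_ng(\Xi_n)]\to\E[R(\Xi)g(\Xi)]$ for every bounded continuous $g$. Then
$\liminf\E R_n^2\ge\E R(\Xi)^2$. If also $\limsup\E R_n^2\le\E R(\Xi)^2$, then
every subsequential limit $(R',\Xi)$ of $(R_n,\Xi_n)$ satisfies $R'=R(\Xi)$
almost surely.
\end{lemma}
\begin{proof}
For real bounded continuous $g$, expanding the square gives
\[
 \E(R_n-g(\Xi_n))^2=\E R_n^2-\E R(\Xi)^2+\norm{R-g}_{L^2(\PP)}^2+o(1).
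\]
Such $g$ are dense in $L^2(\PP)$, which proves the first claim. Under the
additional assumption, Fatou's lemma gives
$\E(R'-g(\Xi))^2\le\norm{R-g}^2_{L^2(\PP)}$. Let $g\to R$.
\end{proof}

\section{The canonical realization}\label{sec:realization}

Until Section~\ref{subsec:disk}, $\Omega$ is any bounded domain, and $d$ is its
diameter. We write $L_B$ for $L_{B,\xi}$ when the configuration is understood.

\subsection{Local Palm densities and multiplier bounds}

\begin{lemma}\label{lem:local}
Let $\bz$ be a tuple of distinct points. On the $\sigma$-field generated by
$\xi\cap B$, the measure $\PP^{\bz}$ has density $L_{B,\xi}[\bz]/K[\bz]$ with
respect to $\PP$.
\end{lemma}
\begin{proof}
Let $T_B^{\bz}$ be the compression of $T_B$ to $\cA(\bz)$. The orthogonal
complement of $\cA(\bz)$ is spanned by the $K(\cdot,z_j)$. By Jacobi's formula
for complementary minors, $\det(I-T_B^{\bz})/\det(I-T_B)$ is the determinant of
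the compression of $(I-T_B)^{-1}$ to this complement. It therefore equals
$K_B[\bz]/K[\bz]$. By (D1) and~\eqref{eq:schur}, the density of $\xi\cap B$
under $\PP^{\bz}$ is
\[
 \frac{\det(I-T_B^{\bz})}{n!}\,\frac{K_B[\bz,\bx]}{K_B[\bz]}
 =\frac{\det(I-T_B)K_B[\bx]}{n!}\cdot\frac{K_B^{\bx}[\bz]}{K[\bz]}.
\]
The first factor on the right is the density under $\PP$.
\end{proof}

Put $p(z)=\prod_{x\in\xi\cap B}(z-x)$. By (B2) and (B3), the
space~\eqref{eq:LB} is $p\cA$. Hence
\begin{equation}\label{eq:kappa}
 L_B(z,w)=p(z)\overline{p(w)}\,\kappa_B(z,w),
\end{equation}
where $\kappa_B$ is the kernel of $\cA$ with the norm $f\mapsto\norm{pf}_B$. Its
diagonal is strictly positive.

\begin{lemma}\label{lem:multiplier}\
\begin{enumerate}
\item $L_B[\bz]\ge d^{-k(k-1)}|\Delta(\bz)|^2\prod_{j=1}^kL_B(z_j,z_j)$.
\item Let $a\in\Omega$ and $\varphi=(z-a)\psi$, where $\psi$ and $1/\psi$ are
bounded and analytic. Suppose that $|\varphi|\le1$ on $\Omega$ and
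$|\varphi|\ge\delta>0$ on $\Omega\setminus B$. Then, for both $\kappa=\kappa_B$
and $\kappa=L_B$,
\begin{equation}\label{eq:two-sided}
 |\varphi(z)|^2\kappa(a,a)\kappa(z,z)\le\kappa[a,z]
 \le\delta^{-2}|\varphi(z)|^2\kappa(a,a)\kappa(z,z).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
In the $j$th factor of~\eqref{eq:gram}, use the functions
$f(z)\prod_{i<j}((z-z_i)/d)$, with $f$ in the unit ball of~\eqref{eq:LB}. This
gives (i). For (ii), note that $\cA(a)=\varphi\cA$ and
$\delta\norm{pf}_B\le\norm{p\varphi f}_B\le\norm{pf}_B$. By~\eqref{eq:gram},
\[
 \kappa_B[a,z]=\kappa_B(a,a)\sup_{0\ne f\in\cA}
 \frac{|\varphi(z)f(z)|^2}{\norm{p\varphi f}_B^2},
\]
which proves~\eqref{eq:two-sided} for $\kappa_B$. Multiply by $|p(a)p(z)|^2$ to
obtain it for $L_B$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:domains}(i)}

\begin{proof}
By Lemma~\ref{lem:local}, $L_{B_n}[\bz]$ is a nonnegative martingale with mean
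$K[\bz]$. Lemma~\ref{lem:multiplier}(i) then gives, for distinct points,
\[
 \E\prod_{j=1}^kL_{B_n}(z_j,z_j)\le d^{k(k-1)}\frac{K[\bz]}{|\Delta(\bz)|^2}.
\]
Let all the $z_j$ tend to $z$. By Fatou's lemma, $\E L_{B_n}(z,z)^k$ is bounded
uniformly in $n$ and locally uniformly in $z$. The diagonal of $L_{B_n}$ is a
sum of squared moduli of analytic functions, so its powers are subharmonic. The
mean value inequality and Cauchy--Schwarz give
\begin{equation}\label{eq:Lp}
 \sup_n\E\sup_{E\times E}|L_{B_n}|^k<\infty
 \qquad(E\subset\Omega\text{ compact},\ k\ge1).
\end{equation}

The nonnegative martingales $\int_EL_{B_n}(z,z)\,dm$ are almost surely bounded.
By subharmonicity again, the kernels $L_{B_n}$ almost surely form a normal
family. They also converge at the points $(z,z)$, with $z$ in a countable dense
set. By polarization they have only one limit point $L=L_\Xi$. By~\eqref{eq:Lp},
each martingale $L_{B_n}[\bz]$ is uniformly integrable, and
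Lemma~\ref{lem:local} yields~\eqref{eq:palm-general}. Its case $k=1$ and
polarization show that $L$ does not depend on the exhaustion.

We turn to the zeros. Let $\mu(\{a\})=0$, so that $a\notin\Xi$ almost surely.
For $x\ne a$, multiplication by $(z-x)/d$ shows that
\[
 d^{-2}|a-x|^2L_{B,\xi}(a,a)\le L_{B,\xi\cup\{x\}}(a,a)\le L_{B,\xi}(a,a).
\]
The event $\{\xi:L_{B_n,\xi\setminus\{a\}}(a,a)\to0\}$ is thus unaffected by
finite changes of $\xi$, and is a tail event. Its probability is less than one,
since $\E L(a,a)=K(a,a)>0$. By (D3), $L(a,a)>0$ almost surely.

Fix a countable dense set $\mathscr D\subset\Omega$ containing no atom of $\mu$.
Let $\mathscr G$ be the set of simple $\xi$ for which $L_{B_n,\xi}$ converges
locally uniformly to a kernel $L_\xi$ with $L_\xi(a,a)>0$ for all
$a\in\mathscr D$. It is a Borel set of full measure. Let $\xi\in\mathscr G$ and
$a\in\mathscr D$. The upper bound in~\eqref{eq:two-sided}, with
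$\varphi=(z-a)/d$, shows that $\kappa_B(z,a)\ne0$ when
$|z-a|<\dist(a,\Omega\setminus B)$. By~\eqref{eq:kappa} and Hurwitz's theorem,
\begin{equation}\label{eq:divisor}
 Z(L_\xi(\cdot,a))=\xi\quad\text{on the disk }
 \{|z-a|<\dist(a,\partial\Omega)\}.
\end{equation}
These disks cover $\Omega$. By Cauchy--Schwarz, $L_\xi(z,z)>0$ for
$z\notin\xi$. For $z\in\xi$ we have $L_{B_n,\xi}(z,z)=0$ for all large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:disk}

\begin{proof}
Let $\Omega=\D$ and $B_n=D_{r_n}$. Apply~\eqref{eq:two-sided} for $B=D_r$,
$|a|<r$, with
\[
 \varphi(z)=b_a(z)=\frac{z-a}{1-\bar az},\qquad \delta=\frac{r-|a|}{1-r|a|}.
\]
Since $\delta\to1$ as $r\to1$, for every $\xi\in\mathscr G$ the kernel $L=L_\xi$
satisfies
\begin{equation}\label{eq:equality}
 L[a,z]=|b_a(z)|^2L(a,a)L(z,z)\qquad(a,z\in\D).
\end{equation}
Put $\widetilde L(z,w)=(1-z\bar w)L(z,w)$. Because
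$1-|b_a(z)|^2=(1-|a|^2)(1-|z|^2)/|1-z\bar a|^2$, identity~\eqref{eq:equality}
says that $|\widetilde L(z,a)|^2=\widetilde L(z,z)\widetilde L(a,a)$. Fix
$a_0\in\mathscr D$ and define
\[
 A_\xi(z)=\widetilde L(z,a_0)\,\widetilde L(a_0,a_0)^{-1/2},
\]
with $A_\xi\equiv1$ for $\xi\notin\mathscr G$. This is a Borel map, and
$A_\xi(a_0)>0$. On $\mathscr G$ we have $|A_\xi(z)|^2=\widetilde L(z,z)$, so
polarization gives
\begin{equation}\label{eq:factor}
 L_\xi(z,w)=A_\xi(z)\overline{A_\xi(w)}\,S(z,w).
\end{equation}
This proves~\eqref{eq:reconstruction}, and~\eqref{eq:divisor} gives
$Z(A_\xi)=\xi$.

Substituting~\eqref{eq:factor} in~\eqref{eq:palm-general}
proves~\eqref{eq:palm}. The case $k=1$ determines $|A_\Xi|$ almost surely on a
countable dense set, and hence determines $A_\Xi$ up to a phase. The
integrability in (iii) follows from~\eqref{eq:Lp} and Fatou's lemma. Taking
expectations in~\eqref{eq:palm} gives~\eqref{eq:moments} for $\bz=\bw$.
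Formula~\eqref{eq:cauchy} and polarization give the general case.

It remains to prove~\eqref{eq:rate}. Let $\E_r$ denote conditional expectation
given $\Xi\cap D_r$. By Lemma~\ref{lem:local} and~\eqref{eq:palm-general},
$\E_rL[\bz]=L_{D_r}[\bz]$. For $z\ne a$, \eqref{eq:equality}
and~\eqref{eq:two-sided} therefore give
\[
 \E_r[L(a,a)L(z,z)]=\frac{L_{D_r}[a,z]}{|b_a(z)|^2}
 \le\delta^{-2}L_{D_r}(a,a)L_{D_r}(z,z).
\]
Let $z\to a$ and use Fatou's lemma. Since $a\notin\Xi$ almost surely,
$L_{D_r}(a,a)>0$. The ratio $L(a,a)/L_{D_r}(a,a)$ thus has mean $1$ and second
moment at most $\delta^{-2}$. Finally, $\delta^{-2}-1$ is the right side
of~\eqref{eq:rate}.
\end{proof}

\section{Finite products and continuity}\label{sec:finite}

Let $\mu$ be a finite measure on $\D$ with infinite support. Let $\cP_N$ be the
space of polynomials of degree less than $N$, in the variable $x$, and let
$\Pi_N$ be the orthogonal projection onto it in $L^2(\mu)$. Andr\'eief's
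identity states that, for bounded $\eta$,
\begin{equation}\label{eq:andreief}
 \E\prod_{x\in\Xi_N}\eta(x)
 =\frac{\det[\ip{\eta x^i}{x^j}]_{i,j<N}}{\Gr(x^i:i<N)}.
\end{equation}
The right side is the determinant of the operator $f\mapsto\Pi_N(\eta f)$ on
$\cP_N$.

\subsection{An exact moment identity}

For $\bz\in\D^k$, put
\[
 Q(x)=\prod_{i=1}^k(x-z_i),\qquad
 \widetilde Q(x)=\prod_{i=1}^k(1-\bar z_ix),\qquad
 \sigma(\bz)=\prod_{i=1}^k\widetilde Q(z_i)>0,
\]
and define
\[
 \gamma_N(\bz)=\Gr\bigl((I-\Pi_N)(p_Nx^j/\widetilde Q):0\le j<k\bigr).
\]
This function is continuous in $\bz$. By Hadamard's inequality it is locally
bounded, uniformly in $N$.

\begin{lemma}\label{lem:exact}
Let the $z_i$ be distinct, and let $K_V$ be the reproducing kernel of
$V=\cP_{N+k}/\widetilde Q\subset L^2(\mu)$. Then
\begin{equation}\label{eq:exact}
 \E\prod_{i=1}^k|F_N(z_i)|^2
 =\sigma(\bz)^2\gamma_N(\bz)\frac{K_V[\bz]}{|\Delta(\bz)|^2}.
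\end{equation}
\end{lemma}

This is an average of a ratio of characteristic polynomials. Other expressions
for such averages are given in~\cite{AP}.

\begin{proof}
We compute $\mathsf G=\Gr(x^l/\widetilde Q:l<N+k)$ in two ways. Throughout,
$0\le i<N$ and $0\le j<k$.

The functions $x^j/\widetilde Q$ and $x^iQ/\widetilde Q$ arise from the
$x^l/\widetilde Q$ by a unitriangular change of basis. The second group spans
the subspace of $V$ that vanishes on $\bz$. By~\eqref{eq:projection},
\[
 \mathsf G=\Gr(x^iQ/\widetilde Q)\,
 \frac{|\Delta(\bz)|^2}{\sigma(\bz)^2K_V[\bz]}.
\]

Now use the functions $x^i=x^i\widetilde Q/\widetilde Q$ and
$p_Nx^j/\widetilde Q$. Their matrix in the basis $x^l/\widetilde Q$ is the
Sylvester matrix of $p_N$ and $\widetilde Q$, the latter taken with formal
degree $k$. If $p_N=\lambda\prod_s(x-\zeta_s)$, the modulus of its determinant
is $\lambda^k\prod_s|\widetilde Q(\zeta_s)|=\prod_{l=1}^k|p_N^*(z_l)|$. Hence
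\[
 \mathsf G\prod_{l=1}^k|p_N^*(z_l)|^2=\Gr(x^i)\,\gamma_N(\bz).
\]
By~\eqref{eq:andreief} with $\eta=|Q/\widetilde Q|^2$, the left side
of~\eqref{eq:exact} equals
$\prod_l|p_N^*(z_l)|^2\,\Gr(x^iQ/\widetilde Q)/\Gr(x^i)$. Eliminating
$\mathsf G$ completes the proof.
\end{proof}

For $k=1$, the inclusion $\cP_N\subset V$ gives
\begin{equation}\label{eq:lower}
 \E|F_N(z)|^2\ge(1-|z|^2)^2\gamma_N(z)\sum_{n<N}|p_n(z)|^2 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:finite}(i)}

\begin{proof}
Since $\operatorname{Re}(1-\bar zx)^{-1}\ge\frac12$, we have
$\gamma_N(z)\ge|\ip{p_N/(1-\bar zx)}{p_N}|^2\ge\frac14$. Thus~\eqref{eq:lower}
proves the converse assertion.

Assume~\eqref{eq:bpe}, and let $\cA$ be the closure of the polynomials.
Condition (B1) is immediate. A bounded analytic function is the bounded
pointwise limit of its Fej\'er means, which gives (B2). If polynomials $f_n$
tend to $f\in\cA$ and $f(a)=0$, then $(f_n-f_n(a))/(x-a)$ tends to $f/(x-a)$,
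uniformly near $a$ and in $L^2(\mu)$ away from $a$. This gives (B3). By (D4),
$\Xi_N\Longrightarrow\PP$.

Since $V\subset\cA$, we have $K_V[\bz]\le K[\bz]$. By~\eqref{eq:exact},
\eqref{eq:moments} and~\eqref{eq:cauchy},
\begin{equation}\label{eq:upper}
 \E\prod_{i=1}^k|F_N(z_i)|^2\le
 \sigma(\bz)\gamma_N(\bz)\,\E\prod_{i=1}^k|F(z_i)|^2 .
\end{equation}
By continuity, this also holds when points coincide. The mean value inequality
then bounds $\E\sup_{D_r}|F_N|^{2k}$ uniformly in $N$, for all $r<1$ and $k$.
Hence the pairs $(F_N,\Xi_N)$ are tight, and moments converge along every
convergent subsequence. We identify the limit in three steps.

\smallskip
\emph{Step 1: $\sigma(\bz)\gamma_N(\bz)\to1$.}
Weighting the law of $\Xi_N$ by $|F_N(z)|^2$ and normalizing produces the
determinantal process of the space $b_z\cP_N$. These spaces increase, and their
union is dense in $b_z\cA=\cA(z)$. By (D4), the weighted laws converge to
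$\PP^z$. In view of~\eqref{eq:palm}, we conclude:
\begin{equation}\label{eq:applies}
 \begin{gathered}
 \text{if }\E|F_N(z)|^2\to\E|F(z)|^2,\text{ then Lemma~\ref{lem:criterion}
 applies}\\
 \text{to }R_N=|F_N(z)|^2\text{ and }R(\xi)=|A_\xi(z)|^2 .
 \end{gathered}
\end{equation}

Put $s_N=\ip{xp_N}{p_{N+1}}\in(0,1]$. From the definition, $\gamma_N(0)=1$ and
$\gamma_N(0,0)=s_N^2$. By~\eqref{eq:lower} and~\eqref{eq:upper},
$\E|F_N(0)|^2\to K(0,0)=\E|F(0)|^2$. So~\eqref{eq:applies} and~\eqref{eq:upper}
give
\[
 0<\E|F(0)|^4\le\liminf_N\E|F_N(0)|^4\le\liminf_Ns_N^2\;\E|F(0)|^4 .
\]
Therefore $s_N\to1$.

It follows that $\norm{xp_N-p_{N+1}}^2\le2-2s_N\to0$, and by induction
$\norm{x^lp_N-p_{N+l}}\to0$ for each $l$. If $f=\sum f_lx^l$ with
$\sum|f_l|<\infty$, dominated convergence gives
\[
 \Bigl\|(I-\Pi_N)(p_Nf)-\sum_{l\ge0}f_l\,p_{N+l}\Bigr\|\longrightarrow0 .
\]
Thus $\gamma_N(\bz)$ tends to the Gram determinant of the functions
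$x^j/\widetilde Q$, $j<k$, in the Hardy space $H^2(\D)$. For distinct points
these functions lie in the span of the $S(\cdot,z_i)$.
By~\eqref{eq:projection} and~\eqref{eq:cauchy}, their Gram determinant is
$|\Delta(\bz)|^2/(\sigma(\bz)^2S[\bz])=1/\sigma(\bz)$. This value extends to all
$\bz$ by continuity.

\smallskip
\emph{Step 2: the modulus.}
By Step~1, \eqref{eq:lower} and~\eqref{eq:upper}, for every $z$ we have
\[
 \E|F_N(z)|^2\to\E|F(z)|^2,\qquad
 \limsup_N\E|F_N(z)|^4\le\E|F(z)|^4 .
\]
Let $(G,\Xi)$ be a subsequential limit of $(F_N,\Xi_N)$. By~\eqref{eq:applies},
$|G|=|A_\Xi|$ almost surely on a countable dense set. Hence $G=U'A_\Xi$ for a
random $U'\in\T$.

\smallskip
\emph{Step 3: the phase.}
Write $a=a_0$. Fix $k\ge1$ and $0\le v\in C_c(\D)$, and put
\[
 \eta(x)=e^{-v(x)}\Bigl(\frac{a-x}{1-a\bar x}\Bigr)^k .
\]
Let $K_v$ be the kernel of $\cA$ for the equivalent norm of $L^2(e^{-v}\mu)$,
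and let $g(x)=(1-\bar ax)^kK_v(x,a)$. This is a nonzero element of $\cA$. For
every $f\in\cA$,
\[
 \ip{\eta f}{g}=\int(a-x)^kf(x)\overline{K_v(x,a)}\,e^{-v(x)}d\mu(x)=0 .
\]
Factor the operator in~\eqref{eq:andreief} as multiplication
$\cP_N\to\eta\cP_N$ followed by $\Pi_N:\eta\cP_N\to\cP_N$. In orthonormal bases,
the determinant of the first map has modulus $(\E\prod|\eta(x)|^2)^{1/2}$. The
second map is a contraction. Its adjoint is the projection onto $\eta\cP_N$,
which annihilates $g$. Testing the adjoint on $\Pi_Ng$ shows that the least
singular value is at most
\[
 \varepsilon_N=\norm{g-\Pi_Ng}/\norm{\Pi_Ng}\longrightarrow0 .
\]
After multiplying by $|p_N^*(a)|^k$, we obtain
\[
 \bigl|\E[F_N(a)^ke^{-\ip v{\Xi_N}}]\bigr|
 \le\varepsilon_N\bigl(\E|F_N(a)|^{2k}\bigr)^{1/2}\longrightarrow0 ,
\]
where $\ip v\xi=\sum_{x\in\xi}v(x)$. Consequently
$\E[(U')^kA_\Xi(a)^ke^{-\ip v\Xi}]=0$ for every $v$. Laplace functionals
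determine finite complex measures on $\Conf(\D)$, and $A_\Xi(a)>0$. Therefore
$\E[(U')^k\mid\Xi]=0$ for all $k\ge1$. Thus $U'$ is uniform and independent of
$\Xi$, and every subsequential limit has the law of $(F,Z(F))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}(ii)--(iii)}

\begin{proof}
(ii) Here $p_N^*=M(N)^{-1/2}$. By the radial decomposition
of~\cite[Theorem~26]{HKPV}, the squared moduli of the points of $\Xi_N$ are
distributed as independent variables $Y_0,\dots,Y_{N-1}$ with
$\E Y_n^u=M(n+u)/M(n)$. Hence
\[
 M(0)|F_N(0)|^2\overset d=W_N:=\prod_{n<N}\frac{Y_n}{\E Y_n}.
\]
By the proof of (i), the martingale $W_N$ is bounded in every $L^p$, and its
limit $W$ has the law of $M(0)|F(0)|^2$. In particular $W>0$ almost surely, and
$\E W_N^u\to\E W^u<\infty$ for $u\ge0$.

For $u<0$, the inequalities of Jensen and Fatou give
$\E W_N^u\uparrow\E W^u$. If $M(u)=\infty$, then already $\E W_1^u=\infty$.
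Otherwise let $\ell=\log M$, which is convex and decreasing on $[u,\infty)$. For
$n\ge1$,
\begin{align*}
 \log\E(Y_n/\E Y_n)^u&=\ell(n+u)-\ell(n)+|u|\bigl(\ell(n+1)-\ell(n)\bigr)\\
 &\le|u|\bigl(\ell'(n+1)-\ell'(n+u)\bigr).
\end{align*}
The last terms are summable, because $\ell'$ is nondecreasing and negative. So
$\E W^u<\infty$. For complex $u$ with $M(\operatorname{Re}u)<\infty$, we have
$W_N^u\to W^u$ almost surely and $\E|W_N^u|\to\E|W^u|$. The convergence
therefore holds in $L^1$, which is~\eqref{eq:mellin}.

(iii) Let $G_j$ be the canonical function of $\cA_j$. By~\eqref{eq:moments} and
Cauchy's estimates, $\E|G_j(z)|^2$ and $\E|G_j(z)|^4$ converge locally uniformly
to the corresponding moments of $F$. In particular the functions are tight. By
(D4), $\PP_j\to\PP$ and $\PP_j^z\to\PP^z$ weakly. By~\eqref{eq:palm} and
Lemma~\ref{lem:criterion}, every subsequential limit of $(G_j,Z(G_j))$ has the
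form $(U'A_\Xi,\Xi)$ with $U'\in\T$. Its law is invariant under multiplication
of the first coordinate by a constant phase, since this holds for each $j$.
Averaging over that phase shows that $U'$ is uniform and independent of $\Xi$.
\end{proof}

\section{Covariant realizations without a moment assumption}\label{sec:class}

\subsection{A Liouville theorem with optimal tails}

The first lemma rests on the mean value inequality with exponent below one,
which goes back to Hardy and Littlewood; see~\cite{FS}. We include its proof.

\begin{lemma}\label{lem:sup}
Let $v\ge0$ be a random continuous subharmonic function on $\D$ with
$\sup_{|z|\le3/4}t\,\Prob\{v(z)>t\}\to0$. Then $\sup_{D_{1/2}}v$ is thin.
\end{lemma}
\begin{proof}
Let $u\ge0$ be continuous and subharmonic, and put $\rho(z)=\frac34-|z|$. Let
$z_0$ maximize $\rho^4u$ on $D_{3/4}$. On the disk of radius $\rho(z_0)/2$ about
$z_0$ we have $u\le16u(z_0)$. The mean value inequality on this disk gives
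$u(z_0)\le\frac{16}{\pi}\rho(z_0)^{-2}u(z_0)^{1/2}\int_{D_{3/4}}u^{1/2}dm$.
Hence
\[
 \sup_{D_{1/2}}u^{1/2}\le C\int_{D_{3/4}}u^{1/2}\,dm
\]
with an absolute constant $C$. Apply this to $u=(v-t)^+$. Markov's inequality
gives
\[
 \Prob\Bigl\{\sup_{D_{1/2}}v>2t\Bigr\}\le\frac{C}{\sqrt t}
 \int_{D_{3/4}}\int_0^\infty\frac{\Prob\{v(z)>t+y\}}{2\sqrt y}\,dy\,dm(z).
\]
The right side is $o(1/t)$, because
$\int_0^\infty y^{-1/2}(t+y)^{-1}dy=\pi t^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:liouville}
Let $h$ be a random real harmonic function on $\D$ with
$h\circ\phi\overset d=h$ for all $\phi\in\Aut(\D)$. If one of $h(0)^+$, $h(0)^-$
and $|\nabla h(0)|$ is thin, then $h$ is almost surely a constant function.
\end{lemma}
\begin{proof}
The second case reduces to the first on replacing $h$ by $-h$. Fix a rational
number $c$. Put $Y=\sup_{D_{1/2}}(h-c)^+$ in the first case, and
$Y=\sup_{D_{1/2}}|h-h(0)|$ in the third. The laws of $h(z)$ and of
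$(1-|z|^2)|\nabla h(z)|$ do not depend on $z$. Lemma~\ref{lem:sup}, applied to
$(h-c)^+$ or to $|\nabla h|$, shows that $Y$ is thin.

For a continuous function $\psi$ on the line, write
\[
 J(\psi)=\frac4\pi\int_{D_{1/2}}\psi(h-c)\,dm-\psi(h(0)-c).
\]
Let $J_c=J(y\mapsto y^+)$, which is nonnegative by Jensen's inequality. For
$t>0$, let $\chi_t(y)$ be $0$ for $y\le0$, $y^2/(2t)$ for $0\le y\le t$, and
$y-t/2$ for $y\ge t$. We claim that
\[
 J(\chi_t)\le Y^2/(2t).
\]
In the first case this follows from $0\le\chi_t(y)\le(y^+)^2/(2t)$. In the third
case, expand $\chi_t$ about $h(0)-c$. Its derivative is $1/t$-Lipschitz, and the
linear term averages to zero because $h$ is harmonic.

The function $\psi_t(y)=y^+-\chi_t(y)$ takes values in $[0,t/2]$. So
$J(\psi_t)\ge-t/2$, and $\E J(\psi_t)=0$ by invariance. On $\{Y\le t\}$ use
instead the bound $J(\psi_t)\ge J_c-Y^2/(2t)$. We obtain
\[
 \E[J_c;\,Y\le t]\le\frac{\E\min(Y,t)^2}{2t}
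 =\frac1t\int_0^ts\,\Prob\{Y>s\}\,ds\longrightarrow0 .
\]
Thus almost surely $J_c=0$ for all rational $c$. But if $h$ is not constant,
there is a rational $c$ with $h(0)<c<\sup_{D_{1/2}}h$, and then $J_c>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}

\begin{proof}
Let $\cA=A^2(\mu_\alpha)$ and $A^\alpha_\xi=\Gamma(1+\alpha)^{1/2}A_\xi$. By
Theorem~\ref{thm:finite}(ii), $\E|F_\alpha(0)|^{2u}<\infty$ for $u>-1$. Hence
$\log|F_\alpha(0)|$ has all moments. By Theorem~\ref{thm:main}(iii) and
H\"older's inequality,
\begin{equation}\label{eq:logder}
 \E\left|\frac{F_\alpha'(0)}{F_\alpha(0)}\right|
 \le\bigl(\E|F_\alpha'(0)|^3\bigr)^{1/3}
 \bigl(\E|F_\alpha(0)|^{-3/2}\bigr)^{2/3}<\infty .
\end{equation}
This proves the necessity of the condition in (i).

\smallskip
\emph{Sufficiency in \textup{(i)}, and \textup{(ii)}.}
Let $G$ be a covariant realization with zeros $\Xi$. The quotient
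$G/A^\alpha_\Xi$ is analytic and zero-free, so $h=\log|G/A^\alpha_\Xi|$ is
harmonic. We check that it is invariant. The map
$f\mapsto(f\circ\phi)/C_{\alpha+1,\phi}$ is unitary on $L^2(\mu_\alpha)$,
preserves $\cA$, and sends $\cA(\phi(z))$ onto $\cA(z)$. Therefore
$\xi\mapsto\phi^{-1}\xi$ preserves $\PP$ and sends $\PP^{\phi(z)}$ to $\PP^z$.
By~\eqref{eq:palm}, $d\PP^z/d\PP=(1-|z|^2)^\alpha|A_\xi(z)|^2$. Since
$|C_{\alpha,\phi}(z)|^2=(1-|z|^2)^\alpha/(1-|\phi(z)|^2)^\alpha$, it follows that
almost surely
\[
 |A_\Xi\circ\phi|=|C_{\alpha,\phi}|\,|A_{\phi^{-1}\Xi}| .
\]
The harmonic function attached to $G_\phi=(G\circ\phi)/C_{\alpha,\phi}$ is
therefore $h\circ\phi$. As $G_\phi\overset d=G$, we get
$h\circ\phi\overset d=h$.

By~\eqref{eq:logder} and the integrability of $\log|F_\alpha(0)|$, each of our
three hypotheses on $G$ implies one of the hypotheses of
Lemma~\ref{lem:liouville}. Thus $h$ is almost surely a constant function.

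We finish by reducing to the square-integrable case. Put
\[
 \beta(f)=\log|f(0)/A^\alpha_{Z(f)}(0)|,\qquad
 \Psi(f)=e^{\arctan\beta(f)-\beta(f)}f .
\]
Since $\beta(G_\phi)=h(\phi(0))=\beta(G)$, we have $\Psi(G)_\phi=\Psi(G_\phi)$.
So $\Psi(G)$ is a covariant realization. Its logarithmic modulus at zero is
$\arctan\beta(G)+\log|A^\alpha_\Xi(0)|$, which is square integrable.
By~\cite[Theorem~1.2(ii)]{FGHZ}, recalled in~\eqref{eq:scale},
$\Psi(G)\overset d=\Lambda'F_\alpha$ with $\Lambda'$ independent of $F_\alpha$.
Now $\Psi^{-1}(f)=e^{\tan\beta(f)-\beta(f)}f$ and
$\beta(\Lambda'F_\alpha)=\log\Lambda'$. Hence~\eqref{eq:scale} holds with
$\Lambda=\exp(\tan\log\Lambda')$.

\smallskip
\emph{Proof of \textup{(iii)}.}
We use the Herglotz integral of a Cauchy random measure, written as a LePage
series~\cite{SaT}. Let $\tau_1<\tau_2<\cdots$ be a Poisson process of unit rate,
let $\zeta_n$ be uniform on $\T$, and let $\epsilon_n$ be random signs. Take all
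of these independent, and independent of $F_\alpha$. For $\lambda>0$ put
\[
 g(z)=\lambda\sum_{n\ge1}\frac{\epsilon_n}{\tau_n}\,
 \frac{\zeta_n+z}{\zeta_n-z},\qquad h=\operatorname{Re}g .
\]
Since $\sum\tau_n^{-2}<\infty$, this series with random signs converges almost
surely in $L^2(D_r,dm)$ for each $r<1$, and hence locally uniformly. Let
$P(z,\zeta)$ be the Poisson kernel and $d\zeta$ the uniform probability on
$\T$. For real $y_j$, the exponential formula for Poisson processes gives
\[
 \E\exp\Bigl\{i\sum_jy_jh(z_j)\Bigr\}
 =\exp\Bigl\{-\frac{\pi\lambda}2
 \int_\T\Bigl|\sum_jy_jP(z_j,\zeta)\Bigr|\,d\zeta\Bigr\}.
\]
Because $P(\phi(z),\phi(\zeta))|\phi'(\zeta)|=P(z,\zeta)$, we obtain
$h\circ\phi\overset d=h$. As $g(0)$ is real, $g\circ\phi=\tilde g+i\vartheta$,
where $\tilde g\overset d=g$ and $\vartheta=\operatorname{Im}g(\phi(0))$.

Let $G=e^gF_\alpha$. Then
$G_\phi=e^{\tilde g}\cdot e^{i\vartheta}(F_\alpha)_\phi$. Given $g$, the second
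factor has the law of $F_\alpha$. So $G$ is a covariant realization of
$H_\alpha$. The variables $h(0)$, $\operatorname{Re}g'(0)$ and
$\operatorname{Im}g'(0)$ are Cauchy, with scales that are positive absolute
multiples of $\lambda$. The contributions of $F_\alpha$ to $\log|G(0)|$ and to
$G'(0)/G(0)$ are integrable. The three tail bounds therefore hold for small
$\lambda$. However, $|G'(0)/G(0)|$ is not thin, so~\eqref{eq:scale} fails
by~(i).
\end{proof}

\section{Multiply connected domains}\label{sec:domains}

Let $\Omega$ be bounded by $q+1$ disjoint analytic Jordan curves. We use the
following theorem of Abrahamse and Douglas~\cite{AD}.
\begin{quote}
Let $T$ be a subnormal operator on a separable Hilbert space, with no nonzero
reducing subspace on which it is normal. Suppose that the spectrum of $T$ lies
in $\overline\Omega$ and that of its minimal normal extension lies in
$\partial\Omega$. Then $T$ is unitarily equivalent to multiplication by $z$ on
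the Hardy space of a flat unitary vector bundle over $\Omega$.
\end{quote}
For $a\in\Omega$, the rank of the bundle is the codimension of the range of
$T-a$. The sections of a flat unitary line bundle are the multivalued functions
$f\prod_j(z-c_j)^{\theta_j}$ with $f$ single-valued, for some
$\theta\in[0,1)^q$. In rank one, $T$ is therefore unitarily equivalent to
multiplication by $z$ on $H^2_\theta$.

We also use a standard fact about Hardy spaces~\cite{Fisher}: if
$v\in H^2(\Omega)$, then $\log|v|$ is at most the harmonic extension of its
boundary values. Equality follows when also $1/v\in H^2(\Omega)$.

\subsection{The limit space is a weighted Hardy space}

\begin{lemma}\label{lem:model}
For each $\xi\in\mathscr G$, there are $\theta\in[0,1)^q$ and
$F\in\Hol(\Omega)$ with $L_\xi(z,w)=F(z)\overline{F(w)}S_\theta(z,w)$ and
$Z(F)=\xi$.
\end{lemma}
\begin{proof}
Write $L_n=L_{B_n,\xi}$ and $L=L_\xi$. Let $\mathcal K_n$ be the
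space~\eqref{eq:LB} for $B_n$, viewed as a closed subspace of
$\mathcal L_n=L^2(\Omega\setminus B_n,\mu)$. Fix a free ultrafilter, and take
limits along it. Let $\mathcal K\subset\mathcal L$ be the ultraproducts of these
Hilbert spaces. They consist of bounded sequences, modulo those whose norms tend
to zero. Multiplication by $z$ defines a normal operator $\mathsf N$ on
$\mathcal L$. Its spectrum lies in $\partial\Omega$, because for
$a\notin\partial\Omega$ the function $1/(z-a)$ is uniformly bounded on
$\Omega\setminus B_n$ for large $n$.

Each $f=(f_n)\in\mathcal K$ defines an analytic function
$\hat f(z)=\lim f_n(z)=\ip f{e_z}$, where $e_z=(L_n(\cdot,z))_n$. Put
\[
 \mathcal K_0=\{f\in\mathcal K:\hat f=0\},\qquad
 \mathcal M=\mathcal K\ominus\mathcal K_0 .
\]
The space $\mathcal M$ is the closed span of the $e_z$, and
$\ip{e_w}{e_z}=L(z,w)$. So $f\mapsto\hat f$ identifies $\mathcal M$ with the
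separable Hilbert space whose reproducing kernel is $L$.

By (B2), both $\mathcal K$ and $\mathcal K_0$ are invariant under $\mathsf N$,
and under $(\mathsf N-a)^{-1}$ for $a\notin\overline\Omega$. Next let
$a\in\Omega\setminus\xi$, and let $f\in\mathcal K$ satisfy $\hat f(a)=0$. Since
$L(a,a)>0$, the sequence $f_n-f_n(a)L_n(\cdot,a)/L_n(a,a)$ also represents $f$.
Its terms vanish at $a$. By (B3),
\begin{equation}\label{eq:division}
 (\mathsf N-a)^{-1}f\in\mathcal K,\quad
 \text{and its associated function is }\hat f/(z-a).
\end{equation}
Thus $\mathcal K_0$ is invariant under every rational function of $\mathsf N$
with poles off $\partial\Omega\cup\xi$. Since $\partial\Omega$ has zero area,
the Hartogs--Rosenthal theorem and a small displacement of the poles show that
these functions are dense in $C(\partial\Omega)$. Hence $\mathcal K_0$ reduces
$\mathsf N$.

It follows that $\mathcal M$ is invariant under $\mathsf N$, and under
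$(\mathsf N-a)^{-1}$ for $a\notin\overline\Omega$. The operator
$T=\mathsf N|_{\mathcal M}$, which multiplies $\hat f$ by $z$, is therefore
subnormal with the required spectra. Suppose that it is normal on a reducing
subspace. For each $a\in\Omega$, the operator $T-a$ is normal and bounded below
on that subspace, and so invertible there. Every function in the subspace then
vanishes at every $a$, and the subspace is zero. Finally,
by~\eqref{eq:division}, the range of $T-a$ for $a\in\Omega\setminus\xi$ is
$\{f\in\mathcal M:\hat f(a)=0\}$. This has codimension one.

The theorem of Abrahamse and Douglas gives $\theta$ and a unitary map
$W:H^2_\theta\to\mathcal M$ that intertwines the multiplications by $z$. Put
$F=W1$. For $f\in H^2_\theta$ and $a\in\Omega$, write $f=f(a)+(z-a)f_1$ with
$f_1\in H^2_\theta$. Then $(Wf)(a)=F(a)f(a)$. So $W$ is multiplication by $F$,
which is the asserted identity of kernels. Since $S_\theta(z,z)>0$, the function
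$F$ vanishes exactly on $\xi$. Its zeros are simple by~\eqref{eq:divisor}.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $F_1,F_2\in\Hol(\Omega)$ be nonzero, and suppose that
\[
 F_1(z)\overline{F_1(w)}S_\theta(z,w)=F_2(z)\overline{F_2(w)}S_{\theta'}(z,w).
\]
Then $\theta=\theta'$, and $F_1/F_2$ is a unimodular constant.
\end{lemma}
\begin{proof}
Multiplication by $v=F_1/F_2$ maps $H^2_\theta$ isometrically onto
$H^2_{\theta'}$. Thus $v,1/v\in H^2(\Omega)$, and
$\int f_1\bar f_2\,(|v|^2w_{\theta'}-w_\theta)\,d\omega=0$ for all polynomials
$f_1,f_2$. By the Stone--Weierstrass theorem, $|v|^2w_{\theta'}=w_\theta$ almost
everywhere on $\partial\Omega$. Hence
\[
 \log|v|=\sum_j(\theta_j-\theta_j')\log|z-c_j|\quad\text{in }\Omega .
\]
The argument of $v$ therefore increases by $2\pi(\theta_j-\theta_j')$ around the
$j$th hole. So each $\theta_j-\theta_j'$ is an integer, and must be zero. Then
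$|v|\equiv1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:domains}(ii)--(iii)}

\begin{proof}
Lemmas~\ref{lem:model} and~\ref{lem:unique} give existence and uniqueness
in~\eqref{eq:twisted}. Fix $a_0\in\mathscr D$ and normalize by $F(a_0)>0$. The
map that sends a normalized pair $(\theta,F)$ to its kernel is continuous and
injective. By the Lusin--Souslin theorem its inverse is Borel. This proves (ii).
Denote the resulting pair by $(\theta_\xi,F_\xi)$.

Suppose that $\theta_\xi$ equals a fixed $\theta$ on a Borel set
$\mathscr G'\subset\mathscr G$ of full measure. By (D2), for $\mu$-almost every
$a$ we have $\xi\cup\{a\}\in\mathscr G'$ for $\PP^a$-almost every $\xi$.
By~\eqref{eq:palm-general}, $\PP^a$-almost every $\xi$ also lies in
$\mathscr G'$ and satisfies $L_\xi(a,a)>0$. Fix one such pair $(a,\xi)$. Passing
to the limit in the Schur complement formula gives
\[
 L_{\xi\cup\{a\}}(z,w)=L_\xi(z,w)-\frac{L_\xi(z,a)L_\xi(a,w)}{L_\xi(a,a)} .
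\]
Since $F_\xi(a)\ne0$, multiplication by $v=F_{\xi\cup\{a\}}/F_\xi$ maps
$H^2_\theta$ isometrically onto its subspace $(z-a)H^2_\theta$. As in
Lemma~\ref{lem:unique}, $|v|=1$ almost everywhere on $\partial\Omega$, and both
$v/(z-a)$ and its reciprocal belong to $H^2(\Omega)$. Hence $\log|v/(z-a)|$ is
the harmonic extension of $-\log|z-a|$ from $\partial\Omega$, and $|v|\to1$ at
the boundary. So $v$ is a proper map onto $\D$ with a single simple zero. Such a
map is conformal, which forces $q=0$.

Finally, suppose that $G$ and $s$ as in (iii) exist. Then almost surely
\[
 |F(z)|^2S_\theta(z,z)=s(z)K(z,z)|G(z)|^2\qquad(z\in\mathscr D),
\]
and in particular $G\not\equiv0$. Take two outcomes in this event, with values
$(\theta,F_1,G_1)$ and $(\theta',F_2,G_2)$. Eliminating $s$ gives
$|F_1G_2|^2S_\theta(z,z)=|F_2G_1|^2S_{\theta'}(z,z)$ on $\mathscr D$. By
continuity, polarization and Lemma~\ref{lem:unique}, $\theta=\theta'$. Thus
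$\theta$ is almost surely constant, and again $q=0$.
\end{proof}

\end{document}
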